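\documentclass[letterpaper]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathbb H}
\newcommand{\pr}{\mathfrak p}
\newcommand{\jj}{\mathbf j}
\newcommand{\po}{\mathsf p}
\newcommand{\e}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{The limit shape of geometric RSK and Whittaker measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the limit shape of the geometric RSK correspondence with i.i.d.\ inverse-gamma weights, for every value of the parameter and every aspect ratio. This gives the macroscopic profile of the Whittaker measure, and the free energy of order $N$ non-intersecting log-gamma polymers in a box of side $N$. The limit is the critical value of a function of two variables built from the ground state integral equation of the quantum Toda chain. We also compute the surface tension of the two-dimensional interface with exponential potential. These results prove, in explicit form, a conjecture of Johnston and O'Connell.
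\end{abstract}
\maketitle

\section{Introduction}

The Robinson--Schensted--Knuth (RSK) correspondence turns a large random input into a Young diagram whose rescaled shape is deterministic. For permutations the limit is the curve of Logan--Shepp and Vershik--Kerov \cite{LS,VK}. For matrices with exponential entries the shape is a Laguerre ensemble (see \cite{Joh} and \cite[\S4.1]{COSZ}), and the limit is the Marchenko--Pastur law. In both cases the law of the shape is an explicit product over pairs of rows.

The geometric RSK correspondence \cite{Kir,NY} is the positive temperature version of this map. It assigns to a positive $n\times N$ matrix a shape $(z_{N,1}(n),\dots,z_{N,n\wedge N}(n))$. The product of the first $k$ coordinates is the partition function of $k$ non-intersecting directed paths. The main theorem of Corwin, O'Connell, Sepp\"al\"ainen and Zygouras \cite[Theorem 3.9]{COSZ} states that for inverse-gamma entries the shape follows a Whittaker measure, and it evaluates the Laplace transform of the \emph{first} coordinate. The Whittaker measure has no product form, and to our knowledge even the leading order of the coordinates in the bulk has remained unknown.

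Our main result (Theorem \ref{main}) gives this leading order for all the bulk coordinates. Let $\psi=\Gamma'/\Gamma$ and $\iota=\sqrt{-1}$. For $B>0$, define a probability density $\rho_B$ on $[-B,B]$ and a number $r(B)$ by
\begin{equation}\label{bethe}
2\pi\rho_B(x)-2\int_{-B}^B\Re\psi\big(1+\iota(x-y)\big)\rho_B(y)\,dy=r(B),\qquad |x|\le B.
\end{equation}
Put $H(u,B)=\int\psi(u+\iota x)\rho_B(x)\,dx$ for $u>0$, and continue it analytically to $u\in\R$. Suppose that the entries are i.i.d.\ inverse-gamma with parameter $\gamma$, and that $(n,N,k)/M\to(\alpha,\beta,\kappa)$ with $0<\kappa<\alpha\wedge\beta$. Then, almost surely,
\begin{equation}\label{introlimit}
\lim_{M\to\infty}\frac1M\log z_{N,k}(n)=\operatorname*{crit}_{u\in\R,\ B>0}\Big\{-\alpha H(\gamma-u,B)-\beta H(u,B)-\kappa\, r(B)\Big\}.
\end{equation}
The right side is the value at the critical point, which we show to be unique. The theorem also gives the limit of the whole output array, and concentration at speed $M^2$ for the $k$-path free energy.

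For $k=1$ the free energy was found by Sepp\"al\"ainen \cite{Sep}, and the formula of \cite{COSZ} led to Tracy--Widom asymptotics \cite{BCR,BCD}. The closest work on several paths is that of Johnston and O'Connell \cite{JO}. They prove that the free energy is linear in $k$ when $k$ is fixed, and that its order is $N^2$ when $k$ is proportional to $N$. They view the output array as a gradient interface with exponential potential. For square matrices they conjecture \cite[\S1.4]{JO} that it converges to the minimiser of a surface tension functional, without a formula for the surface tension or the minimiser. Theorems \ref{main} and \ref{tension} prove the convergence and give both formulas. Johnston and Prochno \cite{JP} compute the surface tension for the hard-core potential, which is the zero temperature case. They note that the Gaussian was the only other two-dimensional $\nabla\phi$ model with an explicit surface tension. For non-crossing polymers in the continuum there are replica predictions of Emig and Kardar \cite{EK}.

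Equation \eqref{bethe} is the one that Sutherland's asymptotic Bethe ansatz \cite{Sut} gives for the ground state of the quantum Toda chain. We assume no Bethe ansatz. The main new ingredient is an upper bound for the norm of the Baxter operator restricted to a box (Proposition \ref{baxter}), which we derive from the Bump--Stade identity and the three lines theorem. An upper bound suffices because the normalising constant of the interface is known exactly.

The analytic part of the proof describes the limit shape through a linear elliptic equation and verifies it with a divergence-free field. This follows the framework of Kenyon and Prause \cite{KP}. Bufetov and Obukhov \cite{BO} recently used that framework for alternating sign matrices, with endpoint differentiation of a Fredholm equation and a degree argument for the critical point. Sections \ref{s-int}, \ref{s-crit} and \ref{s-flow} are close in structure to that part of their work, although we use none of their results. We treat neither the inhomogeneous parameters allowed in \cite{COSZ} nor fluctuations.

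Section \ref{s-rsk} recalls the geometric RSK correspondence. Section \ref{s-main} states the two key propositions and the main theorems. Section \ref{s-deg} compares the formula with known limiting cases, and Section \ref{s-proofs} contains the proofs.

\section{Geometric RSK correspondence}\label{s-rsk}

Let $(d_{ij})_{i,j\ge1}$ be positive weights. For $1\le k\le n\wedge N$ put
\[
\tau_{N,k}(n)=\sum_\pi\prod_{(i,j)\in\pi}d_{ij},\qquad z_{N,k}(n)=\frac{\tau_{N,k}(n)}{\tau_{N,k-1}(n)},\qquad \tau_{N,0}(n)=1.
\]
The sum is over $k$-tuples of disjoint up-right paths, the $l$th of which joins $(1,l)$ to $(n,N-k+l)$. The two tableaux associated with the $n\times N$ matrix can be glued along their common shape into one array,
\[
X_{ij}=\log z_{j+l-1,\,l}(i+l-1),\qquad l=1+(n-i)\wedge(N-j),\qquad 1\le i\le n,\ 1\le j\le N.
\]
The shape occupies the \emph{main diagonal} $\mathcal D=\{(n-l+1,N-l+1):1\le l\le n\wedge N\}$. Transposing $d$ transposes $X$.

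For a nearest-neighbour edge $e$, let $\nabla_eX$ be the value at its upper or right endpoint minus the value at the other endpoint. By \cite[Theorems 3.1 and 3.2]{OSZ}, the map $(\log d_{ij})\mapsto X$ is a volume preserving bijection of $\R^{nN}$, and
\begin{equation}\label{energy}
\sum_{i,j}d_{ij}^{-1}=e^{-X_{11}}+\sum_ee^{-\nabla_eX},\qquad \sum_{i,j}\log d_{ij}=\sum_{v\in\mathcal D}X_v .
\end{equation}

\section{Geometric RSK with random input}\label{s-main}

From now on the weights are independent with density $\Gamma(\gamma)^{-1}x^{-\gamma-1}e^{-1/x}$, where $\gamma>0$. By \eqref{energy}, $X$ has density
\begin{equation}\label{density}
\Gamma(\gamma)^{-nN}\exp\Big(-\gamma\sum_{v\in\mathcal D}X_v-e^{-X_{11}}-\sum_ee^{-\nabla_eX}\Big).
\end{equation}
The marginal of $(e^{X_v})_{v\in\mathcal D}$ is the Whittaker measure of \cite{COSZ} with constant parameters.

\subsection{The critical point}
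We show in Section \ref{s-int} that \eqref{bethe} has a unique solution of unit mass, that $\rho_B$ is even and positive, and that $r$ is a decreasing bijection from $(0,\infty)$ onto $\R$. For $u>0$ set
\[
\Lambda(u,B)=\int\log|\Gamma(u+\iota x)|\,\rho_B(x)\,dx,\qquad H=\partial_u\Lambda .
\]
The function $H$ extends analytically to $\HH=\R\times(0,\infty)$, with $H(-u,B)=-r(B)-H(u,B)$. Let
\[
\Phi(u,B)=-\alpha H(\gamma-u,B)-\beta H(u,B)-\kappa\,r(B),\qquad \mathcal C=\{(\alpha,\beta,\kappa):0<\kappa<\alpha\wedge\beta\}.
\]

\begin{proposition}\label{crit}
For $(\alpha,\beta,\kappa)\in\mathcal C$ the function $\Phi$ has exactly one critical point in $\HH$. This point and the critical value $\varphi(\alpha,\beta,\kappa)$ depend analytically on $(\alpha,\beta,\kappa)$, and $\varphi/(\alpha+\beta)$ is bounded.
\end{proposition}

\subsection{Whittaker functions}
Let $\Psi_\lambda(x)$, with $\lambda\in\mathbb C^m$ and $x\in\R^m$, be the $GL(m,\R)$-Whittaker function of \cite[\S3.2]{COSZ} evaluated at $(e^{x_1},\dots,e^{x_m})$. It is entire in $\lambda$, and it satisfies $|\Psi_\lambda|\le\Psi_{\Re\lambda}$ and $\overline{\Psi_\lambda}=\Psi_{\bar\lambda}$. We use three known facts.

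The first is the Plancherel theorem \cite{STS,KL}. If $\mathcal Wf(\lambda)=\int f\Psi_\lambda\,dx$, then
\begin{equation}\label{planch}
\|f\|_2^2=\int_{\R^m}\mu_f(\nu)\,d\nu,\qquad \mu_f(\nu)=\frac{|\mathcal Wf(\iota\nu)|^2}{(2\pi)^mm!\prod_{i\ne j}|\Gamma(\iota\nu_i-\iota\nu_j)|}.
\end{equation}
The second is the Bump--Stade identity (\cite{Sta}, \cite[Corollary 3.5]{OSZ}), together with its reflected and translated form. For $L\in\R$,
\begin{equation}\label{stade}
\begin{aligned}
\int e^{-e^{-x_m}}|\Psi_\lambda|^2dx&=\prod_{i,j}\Gamma(\lambda_i+\bar\lambda_j)&&\text{if all }\Re\lambda_i>0,\\
\int e^{-e^{x_1-L}}|\Psi_\lambda|^2dx&=e^{-2L\sum_i\Re\lambda_i}\prod_{i,j}\Gamma(-\lambda_i-\bar\lambda_j)&&\text{if all }\Re\lambda_i<0.
\end{aligned}
\end{equation}
The third concerns the Baxter operator $Q_u$, $u>0$, which acts on $L^2(\R^m)$ with kernel
\[
Q_u(x,x')=\exp\Big(-u\sum_{i=1}^m(x_i'-x_i)-\sum_{i=1}^me^{x_i-x_i'}-\sum_{i=1}^{m-1}e^{x'_{i+1}-x_i}\Big).
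\]
It is diagonalised by the Whittaker transform (\cite{GLO}, \cite[Remark 3.8]{COSZ}):
\begin{equation}\label{diag}
\mathcal W(Q_uf)(\iota\nu)=\prod_i\Gamma(u-\iota\nu_i)\;\mathcal Wf(\iota\nu).
\end{equation}

Let $D_L=\{x\in\R^m:x_m\ge0,\ x_1\le L\}$, where $L$ may be negative. The following bound is the key to the paper.

\begin{proposition}\label{baxter}
Let $u,B>0$ and $L_m/m\to r(B)$. Then the operator norms on $L^2(\R^m)$ satisfy
\[
\limsup_{m\to\infty}\frac1m\log\|Q_u\mathbf 1_{D_{L_m}}\|\le\Lambda(u,B).
\]
\end{proposition}

\subsection{Main theorems}
For $a,b>0$ let $\Omega=(0,a)\times(0,b)$, and define on $\Omega$
\[
\xi(x,y)=\varphi(x+\kappa,y+\kappa,\kappa),\qquad \kappa=(a-x)\wedge(b-y).
\]

\begin{theorem}\label{main}
Let $\gamma>0$. Let $n$, $N$ and $1\le k\le n\wedge N$ depend on $M$, with $(n,N,k)/M\to(a,b,\kappa_0)$ and $a,b>0$.
\begin{enumerate}
\item[(i)] For every $\e>0$ there is $c>0$ such that, for all large $M$,
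\[
\PP\Big(\Big|\frac1{M^2}\log\tau_{N,k}(n)-\int_0^{\kappa_0}\varphi(a,b,\kappa)\,d\kappa\Big|>\e\Big)\le e^{-cM^2}.
\]
\item[(ii)] Almost surely, $M^{-1}X_{\lceil Mx\rceil,\lceil My\rceil}\to\xi(x,y)$ uniformly on compact subsets of $\Omega$. In particular \eqref{introlimit} holds.
\end{enumerate}
\end{theorem}

\begin{rem}
For square matrices the critical point has $u=\gamma/2$, and
\[
\varphi(1,1,\kappa)=\max_{B>0}\big\{-2H(\gamma/2,B)-\kappa\,r(B)\big\}.
\]
\end{rem}

As in \cite{FS}, the surface tension at slope $s\in\R^2$ is
\[
\sigma(s)=-\lim_{L\to\infty}L^{-2}\log\int\exp\Big(-\sum_ee^{-\nabla_eX}\Big)dX.
\]
Here $X_v=s\cdot v$ on the boundary of $\{0,\dots,L\}^2$, the interior values are integrated, and $e$ runs over the edges with an interior endpoint.

\begin{theorem}\label{tension}
\begin{enumerate}
\item[(i)] The limit $\sigma$ exists, is continuous, and is symmetric in $(s_1,s_2)$. The map $(u,B)\mapsto s=-(H(-u,B),H(u,B))$ is a bijection from $\HH$ onto $\R^2$, and for $u>0$
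\[
\sigma(s)=\int_{-B}^B\Big(u\Re\psi(u+\iota x)-\log|\Gamma(u+\iota x)|\Big)\rho_B(x)\,dx .
\]
\item[(ii)] Let $\mathcal E(v)=\int_\Omega\sigma(\nabla v)+\gamma\int_0^{a\wedge b}v(a-\kappa,b-\kappa)\,d\kappa$. Then $\mathcal E(\xi)=-ab\log\Gamma(\gamma)$, and $\xi$ is the unique minimiser of $\mathcal E$ in a class $\mathcal V$ that contains every Lipschitz function vanishing at the origin. The class $\mathcal V$ is defined in Section \ref{s-flow}.
\end{enumerate}
\end{theorem}

\section{Degenerations to known results}\label{s-deg}

The computations in this section are formal checks, and they are not used later.

\subsection{A single path}
As $B\to0$ we have $H(u,B)\to\psi(u)$. At $\kappa=0$ the function $\Phi$ then becomes $-\alpha\psi(\gamma-u)-\beta\psi(u)$. Its minimum over $0<u<\gamma$ is the free energy of \cite{Sep}.

\subsection{Zero temperature}
If $\gamma$, $u$ and $B$ are all small, then $\rho_B$ is nearly uniform, $r\approx\pi/B$ and $H\approx-B^{-1}\arctan(B/u)$. For $\alpha=\beta=1$ this gives $\lambda:=\gamma\varphi\approx(\frac14+B^2/\gamma^2)^{-1}$. Since $\partial_\kappa\varphi=-r$, we obtain $|d\kappa/d\lambda|\approx\frac1{2\pi}\sqrt{(4-\lambda)/\lambda}$, the Marchenko--Pastur density.

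\subsection{Infinite temperature}
If $\gamma$, $u$ and $B$ are all large, then $\rho_B$ is nearly the arcsine law, $r\approx-2\log(B/2)$ and $H\approx\log\frac12(u+\sqrt{u^2+B^2})$. This gives
\[
\varphi(1,1,\kappa)\approx-2(1-\kappa)\log\frac\gamma4+\kappa\log\kappa+2(1-\kappa)\log(1-\kappa)-(2-\kappa)\log(2-\kappa),
\]
which agrees with MacMahon's count of non-intersecting paths when all weights equal $1/\gamma$.

\section{Proof of main results}\label{s-proofs}

Positive constants $c,C$ may change from line to line. On functions of $(u,B)$, the subscripts $u$ and $B$ denote partial derivatives.

\subsection{The integral equation}\label{s-int}
Put $g(x)=-2\Re\psi(1+\iota x)$ and $Kf=2\pi f+g*f$. The function $g$ is even and has negative derivative on $(0,\infty)$. At infinity $g(x)=-2\log|x|+O(1)$ and $xg'(x)\to-2$. Since
\[
g(x)=-2\psi(1)-2\int_0^\infty\frac{1-\cos xt}{e^t-1}\,dt,
\]
every real, compactly supported $f\in L^2$ satisfies
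\begin{equation}\label{pos}
\langle f,Kf\rangle\ge2\pi\|f\|_2^2\qquad\text{if }\textstyle\int f=0.
\end{equation}
Let $\po_u(x)=u/(\pi(u^2+x^2))$. Poisson's formula and the recurrence $\psi(w)=\psi(1+w)-1/w$ give
\begin{equation}\label{poisson}
-2\Re\psi(u+\iota\,\cdot\,)*f=\po_u*Kf\quad(u>0),\qquad\text{and in particular}\quad g*f=\po_1*Kf.
\end{equation}

By \eqref{pos} and the Fredholm alternative, \eqref{bethe} has a unique solution with $\int\rho_B=1$. It is even, and it minimises $\langle\rho,K\rho\rangle$ among functions of unit mass on $[-B,B]$, with minimum $r(B)$. Likewise there is a unique odd $\omega_B$ with $K\omega_B(x)=x$ on $[-B,B]$. Both functions are extended by zero. After rescaling to $[-1,1]$ the equations depend analytically on $B$, including at $B=0$. Hence $Br(B)$ is analytic on $[0,\infty)$ with value $\pi$ at $0$. Also $B\rho_B(x)$ is smooth on $\{|x|\le B\}$ and tends to $\frac12$ as $B\to0$, and $\omega_B=O(B)$. Put
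\[
v_B=r(B)-K\rho_B,\qquad q_B=K\omega_B.
\]

\begin{lemma}\label{basic}
We have $\rho_B>0$ on $[-B,B]$. The function $v_B$ is nonnegative, increases on $(B,\infty)$, and has $v_B(B+)=2\pi\rho_B(B)$. For $x>0$ we have $0\le q_B(x)\le x\wedge B$. As distributions on $\R$,
\begin{equation}\label{krein}
\partial_B\rho_B=r'(B)\,\partial_x\omega_B,\qquad r'(B)\,\partial_B\omega_B=\partial_x\rho_B.
\end{equation}
Finally, $-r'(B)\ge c(B^{-1}+B^{-2})\ge c\psi'(B)$ and $|r(B)|\le C(B^{-1}+\log(2+B))$.
\end{lemma}

\begin{proof}
By \eqref{poisson}, $\po_1*v_B-v_B=2\pi\rho_B$. So $v_B$ vanishes on $[-B,B]$, equals $\po_1*v_B$ elsewhere, and tends to $+\infty$. A negative infimum of $v_B$ would be a value of $\po_1*v_B$, which is impossible. Hence $v_B\ge0$, and $2\pi\rho_B=\po_1*v_B>0$ on $[-B,B]$. This also gives the value of $v_B(B+)$. The monotonicity of $v_B$ follows from that of $g$.

Similarly, $q_B$ is odd, equals $x$ on $[-B,B]$, equals $\po_1*q_B$ elsewhere, and tends to $0$. On odd functions, convolution with $\po_1$ acts on $(0,\infty)$ by a positive kernel of mass less than one. Hence $0\le q_B\le B$ on $(0,\infty)$, and $2\pi\omega_B(B)=B-\po_1*q_B(B)>0$.

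The measures $\partial_B\rho_B$ and $\partial_x\omega_B$ have total mass zero. Their atoms at $\pm B$ are $\rho_B(B)$ and $-\omega_B(B)$ respectively, and their images under $K$ on $(-B,B)$ are $r'$ and $1$. So $\omega_B(B)\partial_B\rho_B+\rho_B(B)\partial_x\omega_B$ has no atoms, has mass zero, and has constant image under $K$. It vanishes by \eqref{pos}. This gives $r'=-\rho_B(B)/\omega_B(B)$ and the first identity in \eqref{krein}. The same argument for $\rho_B(B)\partial_B\omega_B+\omega_B(B)\partial_x\rho_B$ gives the second.

Using dilations of $\rho_B$ as competitors in the minimisation problem, we find
\[
-Br'(B)=2\pi\int\rho_B^2-\iint(x-y)g'(x-y)\rho_B(x)\rho_B(y)\,dx\,dy.
\]
The first term is at least $\pi/B$, and it is also at least $\pi\iint_{|x-y|\le1}\rho_B\rho_B$. The second term contributes at least $c\iint_{|x-y|>1}\rho_B\rho_B$. This proves the bound on $r'$. The bound on $r$ follows from its monotonicity, its behaviour at $0$, and $r(B)\ge g(2B)$.
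\end{proof}

In particular $r$ maps $(0,\infty)$ onto $\R$. For $u>0$ define
\[
J(u,B)=\int\Im\psi(u+\iota x)\,\omega_B(x)\,dx,\qquad P=\Lambda-rJ,\qquad A=H_u,\qquad h=-J_u.
\]
Integration by parts in \eqref{krein} gives $\Lambda_B=r'J$ and
\begin{equation}\label{system}
H_B=-r'h,\qquad A=-r'J_B,\qquad P_u=H+rh,\qquad P_B=-rJ_B.
\end{equation}
Apply \eqref{poisson} to $\rho_B$ at $x=0$, and apply its derivative in $x$ to $\omega_B$ at $x=0$. The result is
\begin{align}
H&=-\frac r2+\frac1\pi\int_B^\infty\frac{u\,v_B(x)}{u^2+x^2}\,dx,\qquad\text{so that}\quad A=\frac1\pi\int_{[B,\infty)}\frac{x\,dv_B(x)}{u^2+x^2},\label{repH}\\
h&=\frac1\pi\int_0^\infty\frac{2ux\,q_B(x)}{(u^2+x^2)^2}\,dx=\frac12-\frac1\pi\int_B^\infty\frac{2ux\,(x-q_B(x))}{(u^2+x^2)^2}\,dx.\label{reph}
\end{align}
The positive measure $dv_B$ includes an atom at $B$. Formula \eqref{repH} and the last expression in \eqref{reph} extend $H$ and $h$ smoothly to $\HH$. We extend $J$ and $P$ by integrating in $u$. Then $A$ and $P$ are even in $u$,
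\begin{equation}\label{refl}
H(-u,B)=-r-H(u,B),\qquad h(-u,B)=1-h(u,B),\qquad J(-u,B)=J(u,B)+u,
\end{equation}
and \eqref{system} holds on all of $\HH$. It follows that $H$ and $r$ both solve
\begin{equation}\label{pde}
f_{uu}+f_{BB}=(r''/r')f_B.
\end{equation}
Solutions of \eqref{pde} are real analytic, by ellipticity.

\begin{lemma}\label{est}
Write $R=|u+\iota B|$ and $\ell=R^{-1}+\log(2+R)$.
\begin{enumerate}
\item[(a)] $A$ is strictly decreasing in $|u|$, $0<A\le2\psi'(R)$, and $|A_u|\le2A/R$. If $B\le1$ then $A\ge c/R^2$.
\item[(b)] $0<h<1$ and $|h_u|\le CB/R^2$. If $u\ge0$ then $h\le B/R$.
\item[(c)] $0<J_B\le C$ and $c(B\wedge1)^3R^{-2}\le J\le CR$.
\item[(d)] $|H|\le C\ell$ if $u\ge0$ or $B\ge1$. Everywhere, $|\nabla P|\le C\ell$, $|P_{uu}|\le C\ell/R$ and
\[
|P|\le C\big(\log(2+R^{-1})+R\log(2+R)\big).
\]
\item[(e)] As $B\to0$, locally uniformly in $u>0$, we have $A\to\psi'(u)$, $H\to\psi(u)$ and $P\to\log\Gamma(u)$. Moreover $J$, $h$ and $BJ_B$ are $O(B^3)$.
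\end{enumerate}
\end{lemma}

\begin{proof}
Part (e) is immediate from the definitions. For (a), formula \eqref{repH} gives the monotonicity, the bound on $A_u$, and $A(u,B)\le2A(R,B)\le2\psi'(R)$. The atom of $dv_B$ gives $A\ge2B\rho_B(B)/R^2$.

For (b), formula \eqref{reph} and $0\le q_B\le x\wedge B$ give $0<h\le\frac12\wedge\frac B{\pi u}$ for $u>0$. The first form of \eqref{reph} gives $|h_u|\le CB/u^2$, and the second gives $|h_u|\le C/B$.

For (c), we have $J_B=A/|r'|\le C$ by (a) and Lemma \ref{basic}, and $J_B\ge cB^2/R^2$ when $B\le1$. Integrate in $B$, starting from $J(u,0+)=\max(-u,0)$.

For (d), the definition gives $|H(1+R,B)|\le C\log(2+R)$. Integrating (a) from $u$ to $1+R$ gives the bound on $H$ for $u\ge0$, and \eqref{refl} extends it to $B\ge1$. The bounds on $P_u=H+rh$, $P_{uu}=A+rh_u$ and $P_B=rA/r'$ follow for $u\ge0$ from (a), (b) and Lemma \ref{basic}, and for $u<0$ by evenness. The bound on $P$ follows by integration.
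\end{proof}

\begin{lemma}\label{compare}
Let $\rho$ be a probability density with finite first moment, and suppose that $K\rho\le r(B)$ almost everywhere. Then $\int\log|\Gamma(u+\iota x)|\rho(x)\,dx\le\Lambda(u,B)$ for all $u>0$.
\end{lemma}

\begin{proof}
Since $\Lambda_B=r'J$, we have
\begin{equation}\label{Lam}
\Lambda(u,B)=\log\Gamma(u)-\int_0^BJ_B(u,b)\,(r(b)-r(B))\,db .
\end{equation}
We claim that
\begin{equation}\label{mix}
\log|\Gamma(u+\iota x)|=\log\Gamma(u)-\int_0^\infty J_B(u,b)\,v_b(x)\,db .
\end{equation}
The difference $f$ of the two sides is even and continuous. By the symmetry of $K$, $\langle v_b,\rho_{B'}\rangle=(r(b)-r(B'))_+$. So \eqref{Lam} gives $\int_0^{B'}f(x)B'\rho_{B'}(x)\,dx=0$ for every $B'>0$. Differentiating in $B'$ yields a homogeneous Volterra equation of the second kind with locally bounded kernel. Hence $f=0$.

For the given $\rho$ we have $\langle v_b,\rho\rangle\ge0$ and $\langle v_b,\rho\rangle=r(b)-\langle\rho_b,K\rho\rangle\ge r(b)-r(B)$. Integrate \eqref{mix} against $\rho$, use $J_B>0$, and compare with \eqref{Lam}.
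\end{proof}

\subsection{Proof of Proposition \ref{crit}}\label{s-crit}
For a function $f$ on $\HH$ write $\hat f(u,B)=f(\gamma-u,B)$. By \eqref{system},
\begin{equation}\label{grad}
\Phi_u=\alpha\hat A-\beta A,\qquad \Phi_B=|r'|\,(\kappa-\alpha\hat h-\beta h).
\end{equation}
Normalise $\alpha+\beta=1$, with $0<\alpha<1$. Define $\Xi=(\Xi_1,\Xi_2)$ on $\HH$ by
\[
\Xi_1=\frac A{A+\hat A},\qquad \Xi_2=\Xi_1\hat h+(1-\Xi_1)h.
\]
Then $\nabla\Phi$ equals $(\alpha,\kappa)-\Xi$ multiplied by a triangular matrix with positive diagonal.

By Lemma \ref{est}, $\Xi$ extends continuously to the closed disc $\overline\HH\cup\{\infty\}$, as follows. At $(0,0)$ we have $A\to\infty$, so $\Xi\to(1,0)$. Similarly $\Xi\to(0,0)$ at $(\gamma,0)$. At other real points $A\to\psi'(|u|)$ and $h\to\mathbf 1_{u<0}$. For large $R$ we have $\hat A/A=1+O(1/R)$ and $h+\hat h=1+h(u,B)-h(u-\gamma,B)=1+O(1/R)$, so
\begin{equation}\label{apex}
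\Xi=(\tfrac12,\tfrac12)+O(1/R).
\end{equation}
The boundary arcs $0\le u\le\gamma$, $u\le0$ and $u\ge\gamma$ are mapped onto the sides $\kappa=0$, $\kappa=\beta$ and $\kappa=\alpha$ of the triangle $\Delta=\{0<\kappa<\alpha\wedge\beta\}$. Only $\infty$ is mapped from the boundary to $(\frac12,\frac12)$. Therefore the boundary curve has winding number $\pm1$ about points of $\Delta$, and $0$ about points outside $\overline\Delta$.

The function $\Phi$ is a nonconstant solution of \eqref{pde}. At a critical point, the first nonconstant term of its Taylor series is therefore a harmonic polynomial, of some degree $d\ge2$. So the critical point is isolated and has index $1-d\le-1$. Comparing with the winding number, we find that for $(\alpha,\kappa)\in\Delta$ there is exactly one critical point, and that it has $d=2$. It is thus nondegenerate, and depends analytically on the parameters. For $(\alpha,\kappa)\notin\overline\Delta$ there is no critical point. There is none for $(\alpha,\kappa)\in\partial\Delta$ either, because it would persist under perturbation. So $\Xi$ is a bijection from $\HH$ onto $\Delta$.

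From now on $(u,B)$ denotes the critical point, as a function on $\mathcal C$. With $\Sigma=\alpha+\beta$ we have
\begin{equation}\label{where}
R+\hat R\le\frac{C\Sigma}{\alpha+\beta-2\kappa},\qquad R\ge\frac{c\beta}\Sigma,\qquad \hat R\ge\frac{c\alpha}\Sigma,\qquad B\ge\frac c\Sigma\min(\kappa,\alpha-\kappa,\beta-\kappa).
\end{equation}
The first bound is \eqref{apex}. The next two follow from $\alpha\hat A=\beta A$ and Lemma \ref{est}(a). For the last, use Lemma \ref{est}(b). If $0\le u\le\gamma$, then $\kappa=\alpha\hat h+\beta h\le B(\alpha/\hat R+\beta/R)$. If $u<0$, then $\beta-\kappa\le\beta h(-u,B)\le\beta B/R$. The case $u>\gamma$ is symmetric.

By \eqref{system} and \eqref{grad},
\[
\varphi=-\alpha P_u(\gamma-u,B)-\beta P_u(u,B)=-\alpha\big[P_u(\gamma-u,B)-P_u(-u,B)\big]+(\alpha-\beta)P_u(u,B).
\]
By Lemma \ref{est}(d) and \eqref{where}, the first form is $O(\Sigma)$ when $R$ is bounded. The second form gives
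\begin{equation}\label{sink}
|\varphi|\le C\Sigma R^{-1}\log R\qquad\text{for large }R.
\end{equation}
This completes the proof. \qed

\subsection{Proof of Proposition \ref{baxter}}
Suppose that the claim fails. Then for some $\e>0$, along a subsequence, there are continuous $f=f_m$ with compact support in $D_{L_m}$ such that $\|f\|_2=1$ and $\|Q_uf\|_2\ge e^{m(\Lambda+2\e)}$. Let
\[
\mathcal G=\Big\{\nu\in\R^m:\sum_i\log|\Gamma(u+\iota\nu_i)|\ge m(\Lambda+\e)\Big\}.
\]
By \eqref{planch} and \eqref{diag}, $\int_{\mathcal G}\mu_f\ge e^{-Cm}$. On $\mathcal G$ we have $\sum|\nu_i|\le Cm$, so the volume of $\mathcal G$ is at most $e^{Cm}$. We can therefore choose $\nu\in\mathcal G$ with distinct coordinates and
\begin{equation}\label{notsmall}
\mu_f(\nu)\ge e^{-Cm}.
\end{equation}
Along a further subsequence, $m^{-1}\sum\delta_{\nu_i}$ converges weakly to a probability measure $\rho$ with finite first moment, and $\int\log|\Gamma(u+\iota x)|\,d\rho\ge\Lambda+\e$. We show that $\rho$ has a density satisfying $K\rho\le r(B)$. This contradicts Lemma \ref{compare}.

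\emph{Step 1: a pointwise bound on $\mu_f$.}
Fix $t\in(0,1)$ and a bounded interval $E$ whose endpoints are not atoms of $\rho$. Put $a_i=t$ if $\nu_i\in E$, and $a_i=1/m$ otherwise. Write $\nu_{ij}=\nu_i-\nu_j$. The function $z\mapsto\mathcal Wf(\iota\nu+za)$ is entire and is bounded on the strip $|\Re z|\le1$. Both weights in \eqref{stade} are at least $e^{-1}$ on $D_{L_m}$. So Cauchy--Schwarz and \eqref{stade} bound this function on the two boundary lines.

The harmonic measure of the strip from $0$ gives each line mass $\frac12$, with conditional law $\varpi(ds)=ds/(2\cosh(\pi s/2))$. By subharmonicity,
\[
\log|\mathcal Wf(\iota\nu)|^2\le1+L_m\sum_ia_i+\sum_{i,j}\int\log|\Gamma(w_{ij}(s))|\,\varpi(ds),
\]
where $w_{ij}(s)=a_i+a_j+\iota(\nu_{ij}+s(a_i-a_j))$. The terms with $i=j$ sum to $O(m\log m)$.

For $i\ne j$ we subtract the term $\log|\Gamma(\iota\nu_{ij})|$ that comes from \eqref{planch}, and write $\Gamma(w)=\Gamma(1+w)/w$. Since $\psi'$ is bounded on $\Re w\ge1$ and $\varpi$ is symmetric,
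\[
\int\log|\Gamma(1+w_{ij})|\,d\varpi-\log|\Gamma(1+\iota\nu_{ij})|=-\tfrac12(a_i+a_j)g(\nu_{ij})+O(t^2).
\]
The remaining part is $\log|\nu_{ij}|-\int\log|w_{ij}|\,d\varpi$. It is at most $0$, because $z\mapsto\log|\iota\nu_{ij}+z(a_i-a_j)|$ is subharmonic and $|a_i-a_j|\le a_i+a_j$. When $\nu_i,\nu_j\in E$ it equals $-\frac12\log(1+4t^2/\nu_{ij}^2)$. Altogether,
\[
\log\mu_f(\nu)\le L_m\sum_ia_i-\sum_{i\ne j}a_i\,g(\nu_{ij})-\frac12\sum_{\substack{i\ne j\\ \nu_i,\nu_j\in E}}\log\Big(1+\frac{4t^2}{\nu_{ij}^2}\Big)+Ct^2m^2+O(m\log m).
\]

\emph{Step 2: passage to the limit.}
Combine this with \eqref{notsmall}, divide by $tm^2$, and let $m\to\infty$. The sum involving $g$ converges because the first moments are bounded, and the singular sum is lower semicontinuous. We obtain
\[
\int_Eg*\rho\,d\rho+\frac1{2t}\iint_{E\times E}\log\Big(1+\frac{4t^2}{(x-y)^2}\Big)d\rho(x)\,d\rho(y)\le r(B)\rho(E)+Ct .
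\]
The singular kernel, including the factor $1/2t$, equals $2\pi\int_0^1\po_{2t\theta}(x-y)\,d\theta$. Its Fourier transform increases to $2\pi$ as $t\downarrow0$. By Parseval's formula, $\rho|_E$ therefore has a square integrable density, and $\int_E(K\rho-r(B))\rho\,dx\le0$. Since $E$ is arbitrary, $K\rho\le r(B)$ almost everywhere on $\{\rho>0\}$.

\emph{Step 3: the maximum principle.}
On $\{\rho=0\}$ we have $K\rho=g*\rho$. The function $g*\rho=\po_1*K\rho$ is continuous and tends to $-\infty$, so it has a maximum $m_0$. Suppose that $m_0>r(B)$. Then $K\rho\le m_0$ almost everywhere, with strict inequality on $\{\rho>0\}$. Hence $\po_1*K\rho<m_0$ everywhere, a contradiction. So $K\rho\le r(B)$ almost everywhere. \qed

\subsection{The pressure}
For $j>0$ let $w_j(s)=\exp(-js-e^{-s})$, so that $\int w_j=\Gamma(j)$. Put $D(j)=\max(1,\Gamma(j),\sup w_j)$. Then
\[
\log D(j)\le C\big(1+j\log_+j+\log_+(1/j)\big).
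\]
For a finite connected subgraph $V$ of $\Z^2$ with positive edge parameters $j_e$, define
\[
Z_V=\int\prod_ew_{j_e}(\nabla_eX)\,dX,
\]
where $X$ is pinned to $0$ at one vertex. If $V_1,\dots,V_q$ are disjoint connected subgraphs of $V$, then
\begin{equation}\label{cut}
Z_V\le\prod_iZ_{V_i}\prod_{e\notin\bigcup V_i}D(j_e).
\end{equation}
To see this, contract each $V_i$, integrate out the edges of a spanning tree of the resulting graph, and bound the other edge weights by their suprema.

Let $Z_m(\jj)$, with $\jj=(j_1,j_2)$, be the partition function of the $m\times m$ square with parameter $j_1$ on horizontal edges and $j_2$ on vertical edges. By H\"older's inequality $\log Z_m$ is convex, and clearly $Z_m\ge e^{-Cm^2}$. By \eqref{cut} the \emph{pressure}
\[
\pr(\jj)=\lim_{m\to\infty}m^{-2}\log Z_m(\jj)
\]
exists. It is finite, convex and symmetric, the convergence is locally uniform, and $\pr(\jj)\le\log D(j_1)+\log D(j_2)$.

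We identify the vertex $(i,j)$ with the square of side $1/M$ centred at $(i-\frac12,j-\frac12)/M$. An edge is located at the midpoint of the side shared by its two squares. Let $d$ and $d_0$ denote the distances to the boundary of the rectangle and to the origin.

\begin{lemma}\label{tile}
Let $V=\{1,\dots,n\}\times\{1,\dots,N\}$ with $(n,N)/M\to(a,b)$. Suppose that $cd^5\le j_e\le C/d_0$ for all edges, uniformly in $M$. Suppose also that off a closed null set $\mathcal N$, the horizontal and vertical parameters converge locally uniformly to the components of a continuous field $\jj$ on $\Omega\setminus\mathcal N$. Then
\[
\limsup_{M\to\infty}M^{-2}\log Z_V\le\int_\Omega\pr(\jj).
\]
\end{lemma}

\begin{proof}
Let $U\subset\Omega\setminus\mathcal N$ be a finite union of closed squares. Apply \eqref{cut} to a tiling of $U$ by $m\times m$ blocks of vertices. The upper limit is then at most
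\[
\int_Um^{-2}\log Z_m(\jj)+\frac{C_U}m+C\int_{\Omega\setminus U}\Big(1+\log_+\frac1d+\frac1{d_0}\log_+\frac1{d_0}\Big).
\]
The last integrand is integrable on $\Omega$. Let $m\to\infty$, and then let $U$ increase to $\Omega\setminus\mathcal N$.
\end{proof}

\begin{lemma}\label{upper}
For all $(u,B)\in\HH$ we have $\pr(J(u,B),J(-u,B))\le P(u,B)$.
\end{lemma}

\begin{proof}
By symmetry and continuity we may assume that $u>0$. Write $j=J(u,B)$ and $P=P(u,B)$. Let $T_m$ be the operator on $L^2(\R^m)$ with kernel
\[
\prod_{i=1}^mw_{u+j}(x_i'-x_i)\prod_{i=1}^{m-1}w_j(x_i-x'_{i+1})=Q_u(x,x')\,e^{-j(x_1'-x_m)}.
\]
We first show that $\|T_m\|\le e^{mP+o(m)}$.

The derivative of $\Lambda(u,B')-jr(B')$ in $B'$ is $r'(B')(J(u,B')-j)$. So this function is maximal at $B'=B$, where it equals $P$. By Proposition \ref{baxter} and compactness, for every $C_1$,
\begin{equation}\label{unif}
\max_{|L|\le C_1m+2}e^{-jL}\|Q_u\mathbf 1_{D_L}\|\le e^{mP+o(m)}.
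\end{equation}

Put $s=x_m'-x_m$ and $\delta=x_1'-x_m'$. If we bound the factors $w_j$ by their suprema, $T_m$ becomes a convolution, whose norm is the product of $m$ integrals. This crude bound shows that the part of the kernel with $s\notin[-\sqrt m,m^2]$ has norm at most $C^me^{-cm^2}$. Multiplication by $e^{\pm j\delta/2}$ shifts the edge parameters by $\mp j/2$. So the same bound shows that the part with $|\delta|>C_1m$ has norm at most $C^me^{-jC_1m/2}$. Both parts are negligible when $C_1$ is large.

Split the rest of the kernel according to the integers $i=\lfloor x_m'\rfloor$ and $L=\lceil\delta\rceil+1$. On each piece, $x'$ lies in a translate of $D_L$ and $e^{-j(x_1'-x_m)}\le e^{-jL+2j+j\sqrt m}$. By \eqref{unif} each piece has norm at most $e^{mP+o(m)}$. For fixed $L$, the pieces have disjoint supports in $x'$, and their supports in $x$ overlap at most $O(m^2)$ times. There are $O(m)$ values of $L$. This proves the bound on $T_m$.

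Now slice the $m\times m$ square into its diagonals in direction $(1,1)$. The edges between two consecutive diagonals form a zigzag path with $2t$ edges, and each $1\le t<m$ occurs twice. Each path defines an integral operator between the $L^2$ spaces of its two diagonals. The extreme diagonals are single vertices. So the product of these operators is a convolution on $L^2(\R)$ with a positive kernel, and its norm is the integral of that kernel, namely $Z_m$.

The parameters along a path alternate between $j$ and $u+j$. For $t\ge2$, bound the third edge from the end carrying parameter $j$ by its supremum. This leaves the tensor product of $T_{t-1}$, or its transpose, with the operator $T$ of a two-edge path. The operator $T$, taken from $L^2(\R^2)$ to $L^2(\R)$, is bounded because $TT^*$ is convolution with an integrable function. Hence $\log Z_m\le2\sum_{t<m}(tP+o(t))+O(m)=m^2P+o(m^2)$.
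\end{proof}

\subsection{The optimal flow}\label{s-flow}
By \eqref{system} and \eqref{grad}, the function $\alpha\hat J-\beta J-\kappa u$ of $(u,B)$ has the same critical point as $\Phi$. Let $S(\alpha,\beta,\kappa)$ be its critical value. Then
\begin{equation}\label{env}
(\partial_\alpha,\partial_\beta,\partial_\kappa)\varphi=-(\hat H,H,r),\qquad (\partial_\alpha,\partial_\beta,\partial_\kappa)S=(\hat J,-J,-u).
\end{equation}

Assume that $a\ge b$; the other case follows by transposition. Map $\Omega$ into $\mathcal C$ by $\kappa=(a-x)\wedge(b-y)$ and $(\alpha,\beta)=(x+\kappa,y+\kappa)$. The diagonal $\{(a-\kappa,b-\kappa)\}$ splits $\Omega$ into a part $\Omega_1$ where $\alpha=a$ and a part $\Omega_2$ where $\beta=b$. Put $\bar u=u$ on $\Omega_1$ and $\bar u=u-\gamma$ on $\Omega_2$. Define
\[
\jj=(j_1,j_2)=\big(J(\bar u,B),J(-\bar u,B)\big),\qquad \bar P=P(\bar u,B),\qquad S^*=S+\gamma\kappa .
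\]
From \eqref{refl} and \eqref{env} we obtain
\begin{equation}\label{stream}
\nabla\xi=-\big(H(-\bar u,B),H(\bar u,B)\big),\qquad (j_2,-j_1)=\begin{cases}\nabla S&\text{on }\Omega_1,\\ \nabla S^*&\text{on }\Omega_2.\end{cases}
\end{equation}

On $\Omega$ we have $\min(\kappa,\alpha-\kappa,\beta-\kappa)=d$ and $\alpha+\beta-2\kappa=x+y$. So \eqref{where} and Lemma \ref{est} show that
\begin{equation}\label{flowbd}
cd^5\le j_1,j_2\le C/d_0,
\end{equation}
locally uniformly in $(a,b)$, and that $\bar P$ is integrable. At the origin $R\to\infty$, so $\xi\to0$ by \eqref{sink}.

At any other boundary point of $\Omega$, the pair $(u,B)$ accumulates only on the corresponding arc of $\{B=0\}$, where $J(u,B)\to\max(-u,0)$. It follows that $S=0$ on the right and bottom sides of $\Omega$, and $S^*=0$ on the top and left sides. On the part of the bottom side that borders $\Omega_2$ we have $S^*=\gamma b$. Thus $\jj$ has no flux through the boundary, except at the origin.

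On the diagonal $a\hat A=bA$, so Lemma \ref{est}(a) gives $u\le\gamma/2$. Along the diagonal we therefore have
\begin{equation}\label{along}
\frac{dS}{d\kappa}=-u,\qquad \frac{dS^*}{d\kappa}=\gamma-u\ge\frac\gamma2 .
\end{equation}

Let $\mathcal V$ be the class of bounded, locally Lipschitz functions $v$ on $\Omega$ that tend to $0$ at the origin and for which $\jj\cdot\nabla v$ is integrable. By \eqref{flowbd} it contains all Lipschitz functions vanishing at the origin. The level curves of $S$ and $S^*$ are the monotone integral curves of $\jj$. By the boundary values just found, they can end only on the diagonal or at the origin. So the coarea formula and \eqref{along} give, for $v\in\mathcal V$ and bounded measurable $f$,
\begin{equation}\label{coarea}
\int_{\Omega_1}\jj\cdot\nabla v=\int_0^bu\,v\,d\kappa,\qquad \int_{\Omega_2}f(S^*)\,\jj\cdot\nabla v=\int_0^bf(S^*)\,(\gamma-u)\,v\,d\kappa .
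\end{equation}
The integrals on the right are taken along the diagonal.

\begin{lemma}\label{action}
We have $\int_\Omega\bar P=ab\log\Gamma(\gamma)$.
\end{lemma}

\begin{proof}
By \eqref{system}, the one-form $-\hat H\,dJ-H\,d\hat J$ on $\HH$ is closed. Let $G$ be a primitive. Again by \eqref{system},
\[
dP=H\,du-r\,dJ,\qquad d\hat P=-\hat H\,du-r\,d\hat J.
\]
The equality of the mixed derivatives of $S$ gives $\partial_\alpha J=-\partial_\beta\hat J$, $\partial_\alpha u=-\partial_\kappa\hat J$ and $\partial_\beta u=\partial_\kappa J$. Hence
\[
\partial_\alpha P+\partial_\beta\hat P=\partial_\kappa G,
\]
so the field $(P,\hat P,-G)$ is divergence-free on $\mathcal C$.

\emph{Boundary values.} On bounded subsets of $\{u\le\gamma/2\}$, Lemma \ref{est} shows that $\hat H$ and $\nabla J$ are bounded, that $H=O(1/B)$, and that $\nabla\hat J=O(B^2)$. So $G$ is Lipschitz there. Normalise it by $G(\gamma/2,0)=0$; then $\hat G=G$. As $B\to0$ we have $G_u=\hat Hh-H\hat h\to\psi(\gamma-u)\mathbf 1_{u<0}$ for $u\le\gamma/2$, $u\ne0$. On $\{B=0\}$ we therefore find
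\begin{equation}\label{Gbd}
G=0\ \ (0\le u\le\gamma),\qquad \hat P+G=\log\Gamma(\gamma)\ \ (u<0),\qquad P+G=\log\Gamma(\gamma)\ \ (u>\gamma).
\end{equation}

\emph{Growth at infinity.} Let $u\le\gamma/2$ and let $R$ be large. By \eqref{system} and \eqref{refl},
\[
(\hat P+G)_B=H(-u,B)J_B(\gamma-u,B)-H(\gamma-u,B)J_B(-u,B).
\]
By Lemma \ref{est}, $H(-u,B)=O(\log R)$ and $J_B=O(1)$, and a shift of the first argument by $\gamma$ changes $H$ and $J_B$ by $O(1/R)$. So the right side is $O(R^{-1}\log R)$. Integrate in $B$, starting from \eqref{Gbd} when $|u|$ is large, and from a fixed compact set otherwise. This gives $\hat P+G=O(\log^2R)$. Also $P-\hat P=O(\log R)$. By symmetry,
\begin{equation}\label{growth}
|P+G|+|\hat P+G|\le C\log^2R\qquad\text{whenever $R$ is large.}
\end{equation}

\emph{The flux.} Apply the divergence theorem on the part of $\mathcal C$ where $\e<\alpha<a$, $\e<\beta<b$ and $\alpha+\beta-2\kappa>\e$. The field is bounded there, by \eqref{where}. As $\e\to0$, the outward flux through the faces $\alpha=a$ and $\beta=b$ tends to $\int_\Omega\bar P$. By \eqref{Gbd}, the flux through $\kappa=0$ vanishes, and the total flux through $\kappa=\alpha$ and $\kappa=\beta$ tends to $-ab\log\Gamma(\gamma)$.

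The three remaining faces have area $O(\e)$. On $\beta=\e$, \eqref{where} gives $c\le\hat R\le C$, so the normal component $\hat P$ is bounded. The face $\alpha=\e$ is symmetric. On $\alpha+\beta-2\kappa=\e$ the normal component is a constant multiple of $(P+G)+(\hat P+G)$. This is $O(\log^2\e)$ by \eqref{where}, \eqref{growth} and Lemma \ref{est}(d). So these three fluxes tend to $0$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
By transposition we may assume that $n\ge N$. Let $\chi$ be the Lipschitz function with $\chi(S^*)=\kappa\wedge\kappa_0$ along the diagonal, extended by constants. By \eqref{along}, $0\le\chi'\le2/\gamma$. Put $f=\chi'(S^*)$ on $\Omega_2$ and $f=0$ on $\Omega_1$. For $|p|\le\gamma/4$, the field $(1-pf)\jj$ has stream function $S$ on $\Omega_1$ and $S^*-p\chi(S^*)$ on $\Omega_2$.

\emph{Step 1: a bound on moments.}
Carry out this construction with $(n,N,k)/M$ in place of $(a,b,\kappa_0)$. For each edge $e$, let $j_e$ be the average of the normal component of $(1-pf)\jj$ over the side shared by the two squares of $e$. This average is $M$ times an increment of the stream function.

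Consider a vertex other than $(1,1)$. Take the sum of $j_e$ over its left and lower edges, and subtract the sum over its right and upper edges. Off $\mathcal D$ the result is $0$, since the stream functions are locally constant on the boundary. The square of a vertex of $\mathcal D$ is bisected by the diagonal. There the result is $M$ times the increment of $S^*-p\chi(S^*)-S$ along the diagonal, which is $\gamma-p$ for the top $k$ vertices and $\gamma$ for the others. Summation by parts gives
\[
\sum_ej_e\nabla_eX=\gamma\sum_{v\in\mathcal D}X_v-p\log\tau_{N,k}(n)-(\gamma N-pk)X_{11}.
\]
The coefficient of $X_{11}$ is forced by invariance under adding a constant to $X$. By \eqref{density},
\[
\E\big[\tau_{N,k}(n)^p\big]=\Gamma(\gamma)^{-nN}\,\Gamma(\gamma N-pk)\,Z_V .
\]
The parameters $j_e$ satisfy the hypotheses of Lemma \ref{tile}. The bounds come from \eqref{flowbd}, and $\mathcal N$ consists of the diagonal and at most one level curve of $S^*$. Together with Lemma \ref{action} this gives
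\begin{equation}\label{moment}
\limsup_{M\to\infty}M^{-2}\log\E\big[\tau_{N,k}(n)^p\big]\le\int_\Omega\Big(\pr\big((1-pf)\jj\big)-\bar P\Big).
\end{equation}

\emph{Step 2: identification of the pressure.}
Take $p=0$ in \eqref{moment}. The left side is $0$, and the integrand is nonpositive by Lemma \ref{upper}. By continuity, $\pr(\jj)=\bar P$ on $\Omega_1$.

Every $(u,B)\in\HH$ occurs at a point of some $\Omega_1$. Indeed, choose $\gamma>2|u|$. Then $\Xi(u,B)$ has $\alpha>\beta$, and we may take $a=b=\alpha$. Neither $\pr$ nor $P$ depends on $\gamma$, so
\begin{equation}\label{pressure}
\pr\big(J(u,B),J(-u,B)\big)=P(u,B)\qquad\text{on }\HH.
\end{equation}
Since $J_B>0$, the map $(u,B)\mapsto(J(u,B),J(-u,B))$ is a diffeomorphism onto an open set. On that set, \eqref{system} and \eqref{refl} give
\begin{equation}\label{gradp}
\nabla\pr=\big(H(-u,B),H(u,B)\big).
\end{equation}
In particular $\nabla\pr(\jj)=-\nabla\xi$ on $\Omega$.

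\emph{Step 3: proof of (i).}
By \eqref{flowbd}, $\pr(\jj/2)$ and $\pr(3\jj/2)$ are bounded above by integrable functions. Also $\pr(\jj)=\bar P$ is integrable. By convexity, the difference quotients $(\pr((1+t)\jj)-\pr(\jj))/t$, for $0<|t|\le\frac12$, are dominated by one integrable function. Thus $\xi\in\mathcal V$, and by dominated convergence and \eqref{coarea} the right side of \eqref{moment} equals
\[
p\int_\Omega f\,\jj\cdot\nabla\xi+o(p)=p\int_0^{\kappa_0}\varphi(a,b,\kappa)\,d\kappa+o(p)\qquad(p\to0).
\]
Chebyshev's inequality, with a small $p$ of each sign, proves (i).

\emph{Step 4: proof of (ii).}
Part (i) holds along every convergent sequence of parameters, so it holds uniformly on compact sets of parameters. A sum of $X$ over a diagonal segment is a difference of two values of $\log\tau$. By the Borel--Cantelli lemma, almost surely every such sum within a given compact subset of $\Omega$ equals the corresponding sum of $M\xi$, up to a uniform error $o(M^2)$. Consequently, for fixed small $\delta>0$, the average of $X/M$ over the triangle
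\[
v+\{(i,j):i,j\ge0,\ i+j\le\delta M\}
\]
differs from the average of $\xi$ over it by $o(1)$, uniformly for $v/M$ in a compact set. By \eqref{energy} we also have, almost surely, $\sum_ee^{-\nabla_eX}\le CM^2$ for large $M$.

Run P\'olya's urn as an up-right walk $(v_i)$ started at $v$. After $i$ steps it is uniform on the $i+1$ accessible sites, so at step $i$ it uses any given edge with probability at most $1/i$. Let $E_i$ be the sum of $e^{-\nabla_eX}$ over the edges available at step $i$, and let $\mathbf E$ denote expectation over the walk. Two applications of Jensen's inequality give, for $l\le\delta M$,
\[
X_v-\mathbf EX_{v_l}\le\sum_{i=1}^l\log\frac{E_i}i\le l\log\frac{CM^2}{l^2}\le CM\delta\log\frac1\delta .
\]
Averaging over $l$ with weights proportional to $l+1$ shows that $X_v/M$ exceeds the average over the triangle by at most $C\delta\log(1/\delta)$. A down-left walk gives the corresponding lower bound. Since $\xi$ is continuous, letting $\delta\to0$ proves (ii). \qed

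\subsection{Proof of Theorem \ref{tension}}
For $s=-(H(-u,B),H(u,B))$ we have $s_1+s_2=r(B)$ and $s_1-s_2=2H(u,B)+r(B)$. The first expression is a bijection in $B$. The second is odd and strictly increasing in $u$, and is unbounded. So $(u,B)\mapsto s$ is a homeomorphism from $\HH$ onto $\R^2$.

Fix $\jj\in(0,\infty)^2$. For boundary values $\eta$ on $\{0,\dots,L\}^2$, let $Y_L(\eta)$ be the integral of $\prod_ew_{j_e}(\nabla_eX)$ over the interior values, where $e$ runs over the edges with an interior endpoint. For the linear boundary values $\eta_s(v)=s\cdot v$, the integral that defines $\sigma(s)$ equals $Y_L(\eta_s)e^{L(L-1)\jj\cdot s}$. As in \eqref{cut}, $Y_L\le C^LZ_{L-1}(\jj)$. Hence
\begin{equation}\label{dirup}
\limsup_{L\to\infty}L^{-2}\log Y_L(\eta_s)\le\pr(\jj)\qquad\text{for all $s$ and $\jj$.}
\end{equation}

For the lower bound take $\jj=(J(u,B),J(-u,B))$, so that $s=-\nabla\pr(\jj)$ by \eqref{gradp}. Let $\E_M$ denote expectation under the probability measure with partition function $Z_M(\jj)$. Fix $L$, and cover the $M\times M$ square by a grid of $L\times L$ cells with a given offset. Remove the interior vertices of all complete cells. The remaining graph is connected and has $O(M^2/L+LM)$ edges, so its partition function is at most $e^{C(M^2/L+LM)}$. The marginal law on this graph is the Gibbs measure of the graph reweighted by the product of the factors $Y_L$. Nonnegativity of relative entropy gives
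\[
\log Z_M\le C(M^2/L+LM)+\sum_{\rm cells}\E_M\log Y_L\big(X|_{\partial\,\rm cell}\big).
\]
The function $\log Y_L$ is concave by Pr\'ekopa's theorem \cite{Pre}, and it is unchanged by adding a constant to $\eta$. Averaging over the $L^2$ offsets and applying Jensen's inequality, we get
\begin{equation}\label{dirlow}
\log Z_M\le C(M^2/L+LM)+L^{-2}(M-L)^2\log Y_L(\bar\eta_M),
\end{equation}
where $\bar\eta_M$ is the mean of the boundary values over all $(M-L)^2$ positions of a cell.

Each increment of $\bar\eta_M$ is the average of $\E_M\nabla_eX$ over a square window of $(M-L)^2$ edges in one direction $i$. Change the parameter by $\pm\delta$ on this window. By Jensen's inequality and Lemma \ref{tile},
\[
\mp\delta\sum_{e\in\text{window}}\E_M\nabla_eX\le M^2\big(\pr(\jj\pm\delta\mathbf e_i)-\pr(\jj)\big)+o(M^2).
\]
Since $\pr$ is differentiable at $\jj$, the average tends to $s_i$. So $\bar\eta_M\to\eta_s$ modulo constants, and \eqref{dirlow} gives $\log Y_L(\eta_s)\ge L^2\pr(\jj)-CL$.

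Together with \eqref{dirup}, this shows that $\sigma$ exists and that
\begin{equation}\label{fenchel}
\sigma(s)=\max_{\jj}\big\{-\jj\cdot s-\pr(\jj)\big\},
\end{equation}
with the maximum attained at $\jj=(J(u,B),J(-u,B))$. In particular $\sigma$ is continuous and symmetric. For $u>0$, \eqref{refl} and \eqref{pressure} give $\sigma(s)=uH-rJ-P=uH-\Lambda$. This proves (i).

For (ii), let $\jj$ again be the flow on $\Omega$, and let $v\in\mathcal V$. By \eqref{fenchel}, $\sigma(\nabla v)\ge-\jj\cdot\nabla v-\bar P$, with equality exactly where $\nabla v=-\nabla\pr(\jj)=\nabla\xi$. By \eqref{coarea}, $\int_\Omega\jj\cdot\nabla v=\gamma\int_0^bv(a-\kappa,b-\kappa)\,d\kappa$. Lemma \ref{action} now gives $\mathcal E(v)\ge-ab\log\Gamma(\gamma)$, with equality if and only if $v=\xi$. \qed

\begin{thebibliography}{COSZ}

\bibitem[BCD]{BCD} G.~Barraquand, I.~Corwin, E.~Dimitrov. Fluctuations of the log-gamma polymer free energy with general parameters and slopes. {\it Probab. Theory Related Fields} {\bf 181} (2021).

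\bibitem[BCR]{BCR} A.~Borodin, I.~Corwin, D.~Remenik. Log-gamma polymer free energy fluctuations via a Fredholm determinant identity. {\it Comm. Math. Phys.} {\bf 324} (2013).

\bibitem[BO]{BO} A.~Bufetov, E.~Obukhov. The limit shape of uniform alternating sign matrices. arXiv:2612.02173.

\bibitem[COSZ]{COSZ} I.~Corwin, N.~O'Connell, T.~Sepp\"al\"ainen, N.~Zygouras. Tropical combinatorics and Whittaker functions. {\it Duke Math. J.} {\bf 163} (2014). arXiv:1110.3489.

\bibitem[EK]{EK} T.~Emig, M.~Kardar. Probability distributions of line lattices in random media from the 1D Bose gas. {\it Nuclear Phys. B} {\bf 604} (2001).

\bibitem[FS]{FS} T.~Funaki, H.~Spohn. Motion by mean curvature from the Ginzburg--Landau $\nabla\phi$ interface model. {\it Comm. Math. Phys.} {\bf 185} (1997).

\bibitem[GLO]{GLO} A.~Gerasimov, D.~Lebedev, S.~Oblezin. Baxter operator and Archimedean Hecke algebra. {\it Comm. Math. Phys.} {\bf 284} (2008).

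\bibitem[Joh]{Joh} K.~Johansson. Shape fluctuations and random matrices. {\it Comm. Math. Phys.} {\bf 209} (2000).

\bibitem[JO]{JO} S.~G.~G.~Johnston, N.~O'Connell. Scaling limits for non-intersecting polymers and Whittaker measures. {\it J. Stat. Phys.} {\bf 179} (2020). arXiv:1909.03219.

\bibitem[JP]{JP} S.~G.~G.~Johnston, J.~Prochno. The macroscopic shape of Gelfand--Tsetlin patterns and free probability. arXiv:2410.10754.

\bibitem[KP]{KP} R.~Kenyon, I.~Prause. Gradient variational problems in $\R^2$. {\it Duke Math. J.} {\bf 171} (2022).

\bibitem[KL]{KL} S.~Kharchev, D.~Lebedev. Integral representations for the eigenfunctions of quantum open and periodic Toda chains from the QISM formalism. {\it J. Phys. A} {\bf 34} (2001).

\bibitem[Kir]{Kir} A.~N.~Kirillov. Introduction to tropical combinatorics. In {\it Physics and Combinatorics (Nagoya, 2000)}, World Scientific, 2001.

\bibitem[LS]{LS} B.~F.~Logan, L.~A.~Shepp. A variational problem for random Young tableaux. {\it Adv. Math.} {\bf 26} (1977).

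\bibitem[NY]{NY} M.~Noumi, Y.~Yamada. Tropical Robinson--Schensted--Knuth correspondence and birational Weyl group actions. {\it Adv. Stud. Pure Math.} {\bf 40} (2004).

\bibitem[OSZ]{OSZ} N.~O'Connell, T.~Sepp\"al\"ainen, N.~Zygouras. Geometric RSK correspondence, Whittaker functions and symmetrized random polymers. {\it Invent. Math.} {\bf 197} (2014). arXiv:1210.5126.

\bibitem[Pre]{Pre} A.~Pr\'ekopa. On logarithmic concave measures and functions. {\it Acta Sci. Math. (Szeged)} {\bf 34} (1973).

\bibitem[STS]{STS} M.~Semenov-Tian-Shansky. Quantisation of open Toda lattices. In {\it Dynamical Systems VII}, Encyclopaedia Math. Sci. 16, Springer, 1994.

\bibitem[Sep]{Sep} T.~Sepp\"al\"ainen. Scaling for a one-dimensional directed polymer with boundary conditions. {\it Ann. Probab.} {\bf 40} (2012).

\bibitem[Sta]{Sta} E.~Stade. Archimedean $L$-factors on $GL(n)\times GL(n)$ and generalized Barnes integrals. {\it Israel J. Math.} {\bf 127} (2002).

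\bibitem[Sut]{Sut} B.~Sutherland. A brief history of the quantum soliton with new results on the quantization of the Toda lattice. {\it Rocky Mountain J. Math.} {\bf 8} (1978).

\bibitem[VK]{VK} A.~M.~Vershik, S.~V.~Kerov. Asymptotics of the Plancherel measure of the symmetric group and the limiting form of Young tables. {\it Soviet Math. Dokl.} {\bf 18} (1977).

\end{thebibliography}
\end{document}
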